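\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\ints}{\mathbb{Z}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\AH}{AH}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\genus}{genus}
\DeclareMathOperator{\ev}{ev}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
Dang, Das, Karagiannis, Obus and Thatte proved that $D_{25}$ and $D_{27}$ are local Oort groups. We give a short proof that uses neither machine computation nor any earlier lifting theorem for wild covers. The branch points of the lift are found in characteristic $p$ by counting equations, and are carried to characteristic zero by tilting. The argument lifts every local $\ints/p^n\rtimes\ints/m$-extension whose first ramification jump is $-1$ modulo $m$. It therefore proves Obus's conjecture for non-abelian groups with cyclic $p$-Sylow subgroup, and it recovers both Hayashi's recent theorem on $D_{p^n}$ and the Oort conjecture for $\ints/p^n$.
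\end{abstract}

\title{Local Oort groups and a dimension count}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$. Our subject is the following question.

\begin{problem}[The local lifting problem]
Suppose a finite group $G$ acts faithfully on $k[[z]]$ by $k$-automorphisms, with ring of invariants $k[[s]]$. Is $k[[z]]/k[[s]]$ the reduction of a $G$-Galois extension $R[[Z]]/R[[S]]$, for some discrete valuation ring $R$ of characteristic zero with residue field $k$?
\end{problem}

One calls $k[[z]]/k[[s]]$ a \emph{local $G$-extension}, and says that it \emph{lifts} if the answer is yes. A Galois cover of curves lifts to characteristic zero exactly when the local extensions at its ramification points do; see the survey \cite{ObSurvey}. If all local $G$-extensions in characteristic $p$ lift, then $G$ is a \emph{local Oort group} for $p$.

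For odd $p$, Chinburg, Guralnick and Harbater \cite{CGH} showed that the only candidates are the cyclic groups and the dihedral groups $D_{p^n}$ of order $2p^n$. The cyclic case is the Oort conjecture, settled by Obus--Wewers \cite{OW} and Pop \cite{Pop}. Bouw and Wewers \cite{BW} treated $D_p$, and Obus \cite{Ob} treated $D_9$. The next two cases are due to Dang, Das, Karagiannis, Obus and Thatte.

\begin{theorem}[{\cite[Theorem 1.3]{DDKOT}}]\label{Tdihedral}
Every local $D_{25}$-extension and every local $D_{27}$-extension lifts to characteristic zero.
\end{theorem}

Their proof rests on two reductions from \cite{Ob}. The first bounds the ramification jumps, and uses the Oort conjecture. The second is a long induction on $n$, which leads to the ``isolated differential data criterion''. That criterion is then checked case by case with Gr\"obner bases. Recently, Kalita and Ray \cite{KR} treated $D_{p^2}$, and Hayashi \cite{Ha} treated all $D_{p^n}$, for $p$ odd. Hayashi starts from the first reduction and the known case $n=1$, and inducts on $n$ using refined Swan conductors and a recurrence obtained from intersection multiplicities.

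The proof given here uses none of these results. It constructs the whole lift in one step, and it is no harder in the following generality.

\begin{theorem}\label{Tmain}
Let $G=\ints/p^n\rtimes\ints/m$ with $n\ge1$ and $p\nmid m$. Consider a local $G$-extension whose $\ints/p^n$-subextension has upper ramification jumps $u_1<\dots<u_n$. If $u_1\equiv-1\pmod m$, then it lifts over a discrete valuation ring finite over $W(k)$.
\end{theorem}

\begin{remark}
For non-abelian $G$, Theorem~\ref{Tmain} is the conjecture of Obus (\cite[Conjecture 1.9]{Ob}, \cite[Conjecture 1.4]{DDKOT}), and the congruence is necessary by \cite[Proposition 1.6]{Ob}. The case $n=1$ is in \cite{BW,BWZ} and the dihedral case is in \cite{Ha}. We know of no earlier proof in general. For $m=1$, the theorem is the Oort conjecture for $\ints/p^n$.
\end{remark}

\begin{remark}
A non-liftable $D_{125}$-extension was proposed in \cite{KT}. Dang and Vasiu \cite{DV} have shown that the obstruction invoked there vanishes.
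\end{remark}

Here is the idea. We look for the lift as a Kummer cover $g^{p^n}=\prod(1-\alpha_jX)^{-a_j}$ with few branch points. Write $\alpha_j=x_j^\sharp$, with $x_j$ in the tilt of the coefficient field. The cover turns out to have the desired reduction if its \emph{moments} $\sum a_j[x_j]^q$, divided by Fontaine's element $[\epsilon]-1$, reduce to the Artin--Schreier--Witt coefficients of the given extension. This is a condition in characteristic $p$, so we may replace $\epsilon$ by a variable $e$. The divided moments then satisfy a triangular system of polynomial equations over $k$, and the given extension is a solution with $e=1$. The solutions with $e=1$ are too few to fill an irreducible component, so each of them deforms to a solution with $e\ne1$.

Besides textbook facts on Witt vectors, dimension and curves, we quote only the formula for the ramification jumps of an Artin--Schreier--Witt extension and the basic properties of the tilt of an algebraically closed field. Both are stated where they are used.

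\subsection{Outline of the paper}
In \S\ref{Smoment} we define moment data, attach one with $e=1$ to the given extension, and show that those with $e\neq1$ come from weighted sets of points (Proposition~\ref{Ppoints}). In \S\ref{Sdim} we count dimensions and obtain the deformation (Corollary~\ref{Cdeform}). In \S\ref{Stest} we compute the reduction of a Kummer cover from its moments (Corollary~\ref{Ctest}). These results are combined in \S\ref{Sresults} to prove Theorems~\ref{Tmain} and~\ref{Tdihedral}. The examples are only illustrations.

\section*{Acknowledgements}
Several ingredients are borrowed. Passing between Kummer and Artin--Schreier--Witt theory by Artin--Hasse exponentials is an idea of Sekiguchi--Suwa \cite{SS} and Matsuda \cite{Ma}; see also \cite{Pu,DN}. Proposition~\ref{Pkappa} is a version of it, expressed through maps studied by Fontaine \cite{Fo} and Bhatt--Morrow--Scholze \cite[\S3]{BMS}. Cartier and moment equations for one step of a cyclic tower appear in \cite{Ob,DDKOT}, and in \cite{KR,Ha} such equations are lifted by finiteness and flatness in place of a Jacobian condition. Pop \cite{Pop} uses a different deformation in characteristic $p$. Comparing a count of equations with the dimension of a special fiber is familiar from Galois deformation theory, as in \cite{KW}. The genus comparison in \S\ref{Sresults} is the standard test for good reduction; see \cite{GM}.

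\section{Moment data}\label{Smoment}

We write $F$, $V$ and $[\,\cdot\,]$ for the Frobenius, Verschiebung and Teichm\"uller maps of Witt vectors. Fix a local $G$-extension $k[[z]]/k[[s]]$ as in Theorem~\ref{Tmain}. The ring of invariants of $\ints/p^n$ is $k[[t]]$, where $t^m=s$. Put $X=1/t$ and
\[
J=\{q\ge1 : q\equiv-1 \pmod m\}=\{q_1<q_2<\cdots\}.
\]

We use the classical jump formula (\cite[Theorem 1.1]{Ga}; see also \cite[\S2]{Ob}): if $f_1,\dots,f_i\in k[X]$ involve only exponents prime to $p$ and are not all zero, then the character of $k((t))$ defined by the Witt vector $(f_1,\dots,f_i)$ has last upper jump $\max_l p^{i-l}\deg f_l$.

\begin{lemma}\label{Lstandard}
We have $m\mid p-1$. The extension $k((z))/k((t))$ is given by an equation $F(y)-y=w$ with
\begin{equation}\label{Ew}
w=\sum_{q\in J,\ p\nmid q}q^{-1}c_q[X]^q\in W_n(k[X]),
\end{equation}
where $(c_q)_{q\in J}$ is a sequence in $W_n(k)$ such that $c_{pq}=pF(c_q)$, and $u_i$ is the largest $q$ with $p^i\nmid c_q$.
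\end{lemma}

\begin{proof}
Each class in $H_n=W_n(k((t)))/(F-1)$ is uniquely a finite sum $\sum_{p\nmid q}q^{-1}c_q[X]^q$ with $q\geq 1$ and $c_q\in W_n(k)$. For $n=1$ this is the Artin--Schreier normal form. The general case follows from the exact sequence $0\to H_1\to H_n\to H_{n-1}\to0$, because $p$ and $V$ agree on $H_n$. Let $w$ be such a sum defining our extension, and define $c_q$ for $p\mid q$ by the rule $c_{pq}=pF(c_q)$.

For $p\nmid q$, write $q^{-1}c_q=\sum_lp^l[b_{q,l}]$. In $H_i$ we have $w=\sum_{q}\sum_{l<i}V^l[b_{q,l}X^q]$, and a nonzero term has last jump $qp^{i-1-l}$. These numbers are distinct, so $u_i$ is their maximum. This is the largest index $q'$ with $p^i\nmid c_{q'}$. In particular, $c_{u_1}$ is a unit and $p\nmid u_1$.

A generator of $\Gal(k((t))/k((s)))$ sends $X$ to $\zeta X$, with $\zeta$ of order $m$. Since $k((z))/k((s))$ is Galois, it multiplies the class of $w$ by some $\gamma\in(\ints/p^n)^\times$. By uniqueness, $[\zeta]^qc_q=\gamma c_q$ for $p\nmid q$. Taking $q=u_1$ gives
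\begin{equation}\label{Egamma}
\gamma=[\zeta]^{u_1}.
\end{equation}
We now use the hypothesis $u_1\equiv-1\pmod m$ for the first time. It gives $\gamma=[\zeta]^{-1}$. Hence $\zeta\in\mathbb F_p$, so that $m\mid p-1$, and $c_q=0$ for $q\notin J$.
\end{proof}

Define $d$ by $q_d=u_n$, and for $1\le j\le d$ let $h_j$ be the number of $i$ with $u_i<q_j$. Thus
\begin{equation}\label{Eh}
0\le h_1\le\dots\le h_d<n,\qquad\text{and}\qquad h_j<i\iff q_j\le u_i.
\end{equation}

Let $\Lambda$ be a $k$-algebra. Write $V^h$ for the ideal of $W_n(\Lambda)$ consisting of the vectors whose first $h$ components vanish; it is generated by $p^h$ if $\Lambda$ is perfect. Extend $F$ to $W_n(\Lambda)[T]$ by $F(T)=T^p$. Since $pJ\subseteq J$, this map preserves
\[
\PP=\bigoplus_{q\in J}W_n(\Lambda)\,T^q.
\]
Given $x=(x_1,\dots,x_d)\in\Lambda^d$, put
\[
N_j=T^{q_1}\prod_{l<j}(T^m-[x_l]^m),\qquad \PP_j=N_j\cdot W_n(\Lambda)[T^m]\qquad(1\le j\le d+1).
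\]
Then $\PP=\PP_1\supseteq\dots\supseteq\PP_{d+1}$, and $\PP_j/\PP_{j+1}$ is free with basis $N_j$. We have $F(N_j)=Q_jN_j$, where
\[
Q_j=T^{(p-1)q_1}\prod_{l<j}\frac{T^{pm}-[x_l]^{pm}}{T^m-[x_l]^m}\in W_n(\Lambda)[T^m].
\]
Hence $F(\PP_j)\subseteq\PP_j$, and for $j\le d$ we can write
\begin{equation}\label{Etriangular}
F(N_j)\equiv\sum_{l=j}^dM_{jl}N_l\pmod{\PP_{d+1}},
\end{equation}
where the $M_{jl}$ are universal integer polynomials in $[x_1],\dots,[x_d]$. The diagonal entry is $M_{jj}=Q_j([x_j])$. Its image in $\Lambda$ is $\Delta_j^{p-1}$, where
\[
\Delta_j=x_j^{q_1}\prod_{l<j}(x_j^m-x_l^m).
\]

\begin{definition}\label{Dmoment}
A \emph{moment datum} over $\Lambda$ is a triple $(e,x,\eta)$, where $e\in\Lambda$, $x\in\Lambda^d$, and $\eta\colon\PP\to W_n(\Lambda)$ is a $W_n(\Lambda)$-linear map vanishing on $\PP_{d+1}$, such that
\begin{enumerate}[\upshape(i)]
\item $\eta(N_j)\in V^{h_j}$ for $1\le j\le d$;
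\item $\eta\circ F=\rho(e)\cdot(F\circ\eta)$, where $\rho(e)=1+[e]+\dots+[e]^{p-1}$.
\end{enumerate}
\end{definition}

By Lemma~\ref{Lstandard}, the choice $e=1$, $x=0$, $\eta(T^q)=c_q$ is a moment datum over $k$. We call it the \emph{initial datum}. When $e\ne1$, a moment datum comes from a weighted set of points.

\begin{proposition}\label{Ppoints}
Let $(e,x,\eta)$ be a moment datum over a perfect field $\Lambda$, with $e\ne1$. Then there are $a_j\in p^{h_j}\ints/p^n\ints$ such that
\[
([e]-1)\,\eta(T^q)=\sum_{j=1}^da_j[x_j]^q\qquad\text{for all }q\in J.
\]
\end{proposition}

\begin{proof}
Call a linear form $\omega$ on $\PP$ \emph{admissible} if it commutes with $F$ and $p^{h_l}\mid\omega(N_l)$ for all $l\le d$. The form $([e]-1)\eta$ is admissible, since $([e]-1)\rho(e)=F([e]-1)$. Let $\ev_j$ be evaluation at $T=[x_j]$. It commutes with $F$ and vanishes on $\PP_{j+1}$. By \eqref{Eh}, the form $a\ev_j$ is therefore admissible for $a\in p^{h_j}\ints/p^n\ints$.

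By descending induction on $j$, it suffices to show the following: if $\omega$ is admissible and vanishes on $\PP_{j+1}$, then $\omega-a_j\ev_j$ kills $N_j$ for some $a_j\in p^{h_j}\ints/p^n\ints$. By \eqref{Etriangular}, the element $v=\omega(N_j)$ satisfies
\[
F(v)=M_{jj}v.
\]
If $\Delta_j=0$, then $p\mid M_{jj}$. As $F$ is an automorphism of $W_n(\Lambda)$, this forces $v=0$, and we take $a_j=0$. If $\Delta_j\ne0$, then $\ev_j(N_j)$ is a unit satisfying the same equation. The quotient $a_j=v/\ev_j(N_j)$ is then fixed by $F$ and divisible by $p^{h_j}$, so it lies in $p^{h_j}\ints/p^n\ints$.
\end{proof}

\begin{remark}
For $n=1$ and $\Lambda$ a perfect field, $\sum_q\eta(T^q)X^q\,dX/X$ is a rational differential form, and condition (ii) says that the Cartier operator multiplies it by $(e-1)^{(p-1)/p}$. So moment data interpolate between exact forms and multiples of logarithmic forms.
\end{remark}

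\section{The dimension count}\label{Sdim}

We first write Definition~\ref{Dmoment} as a system of polynomial equations.

\begin{proposition}\label{Psystem}
Moment data are the points of an affine $k$-scheme $\MM$ of finite type, each of whose irreducible components has dimension at least $d+1$.
\end{proposition}

\begin{proof}
Given $x$, a linear form $\eta$ that vanishes on $\PP_{d+1}$ and satisfies (i) amounts to a choice of elements $v_j=\eta(N_j)\in V^{h_j}$. So the unknowns are $e$, the $d$ elements $x_j$, and $D=\sum_j(n-h_j)$ Witt components of the $v_j$.

Both sides of (ii) are $F$-semilinear and vanish on $\PP_{d+1}$, so it is enough to impose (ii) on $N_1,\dots,N_d$. By \eqref{Etriangular}, this gives
\begin{equation}\label{Esystem}
\rho(e)F(v_j)-\sum_{l=j}^dM_{jl}v_l=0\qquad(1\le j\le d).
\end{equation}
Since $h_l\ge h_j$ for $l\ge j$, the left side automatically lies in the ideal $V^{h_j}$. Its vanishing is thus $n-h_j$ polynomial conditions. Hence $\MM$ is cut out by $D$ equations in $\mathbb A^{1+d+D}_k$, and Krull's height theorem applies.
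\end{proof}

\begin{lemma}\label{Lkernel}
Let $c\in W_n(k)$. The kernel of the additive map $v\mapsto pF(v)-cv$ on $W_n(k)=k^n$ is zero if $c$ is a unit, and has dimension at most one otherwise.
\end{lemma}

\begin{proof}
If $c$ is a unit, iterating $v=c^{-1}pF(v)$ gives $v=0$. If $c=pc'$, the equation says that $F(v)\equiv c'v\pmod{p^{n-1}}$. Write $v=(b_0,\dots,b_{n-1})$. For $i\le n-2$, the $i$th component of this congruence equates $b_i^p$ with a polynomial in $b_0,\dots,b_i$ of degree at most one in $b_i$. So there are only finitely many possibilities for $(b_0,\dots,b_{n-2})$.
\end{proof}

\begin{proposition}\label{Pfiber}
The locus $e=1$ in $\MM$ has dimension at most $d$.
\end{proposition}

\begin{proof}
Stratify the space of $x\in k^d$ according to the set of $j$ with $\Delta_j\ne0$, and consider a stratum on which this set has $r$ elements. If $\Delta_j=0$, then $x_1,\dots,x_{j-1}$ determine $x_j$ up to finitely many choices. So the stratum has dimension at most $r$.

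Fix $x$ in the stratum, and solve \eqref{Esystem} for $v_d,v_{d-1},\dots,v_1$ in turn. As $\rho(1)=p$, the $j$th equation prescribes the value of $pF(v_j)-M_{jj}v_j$. By Lemma~\ref{Lkernel}, its solutions form at most a point if $\Delta_j\ne0$, and at most a curve otherwise. The fiber over $x$ therefore has dimension at most $d-r$.
\end{proof}

\begin{corollary}\label{Cdeform}
There is a moment datum over $k[[\varpi]]$ that has $e\ne1$ and reduces to the initial datum modulo $\varpi$.
\end{corollary}

\begin{proof}
Take an irreducible component of $\MM$ through the initial datum. By Propositions~\ref{Psystem} and~\ref{Pfiber}, it is not contained in the locus $e=1$. It therefore contains an irreducible curve through the initial datum on which $e$ is not constant. Complete the normalization of this curve at a point above the initial datum.
\end{proof}

\begin{example}\label{ExD9}
Let $p=3$, $G=D_9$ and $w=[X]$. Then $(c_1,c_3)=(1,3)$, the jumps are $(1,3)$, and $(h_1,h_2)=(0,1)$. In Witt components, $\rho(e)=((e-1)^2,\rho_1)$ with $\rho_1=e^3-e(e-1)^4$. Writing $v_1=(b_0,b_1)$ and $v_2=(0,b_2)$, the system \eqref{Esystem} becomes
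\[
\begin{cases}
x_1^2b_0=(e-1)^2b_0^3,\\
x_1^6b_1+b_2=(e-1)^6b_1^3+\rho_1b_0^9,\\
(x_2^3-x_1^2x_2)^6\,b_2=(e-1)^6b_2^3.
\end{cases}
\]
One curve through the initial datum is given by $x_1=e-1$, $x_2^3=e^2-e$ and $(b_0,b_1,b_2)=(1,0,\rho_1)$. On it $[e]-1=[x_1]+3[x_2]$, and the weights in Proposition~\ref{Ppoints} are $(a_1,a_2)=(1,3)$.
\end{example}

\section{Test for the reduction of a Kummer cover}\label{Stest}

Let $C$ be the completion of an algebraic closure of $W(k)[1/p]$, with valuation ring $\OO$ and maximal ideal $\mm$. We use the following standard facts (\cite[\S1]{Fo}, \cite[\S3]{Sc}, \cite[\S3]{BMS}).
\begin{itemize}
\item The tilt $\OO^\flat=\varprojlim_{x\mapsto x^p}\OO$ is the valuation ring of a complete algebraically closed field $C^\flat$ of characteristic $p$. It contains $k$ as a coefficient field. We write $\mm^\flat$ for its maximal ideal.
\item The first projection $x\mapsto x^\sharp$ is multiplicative, preserves absolute values, and induces the identity on the residue field $k$. There is a ring homomorphism $\theta\colon W(\OO^\flat)\to\OO$ with $\theta([x])=x^\sharp$.
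\item A compatible system of primitive $p$-power roots of unity gives an element $\epsilon=(1,\zeta_p,\zeta_{p^2},\dots)\in\OO^\flat$, and $|\epsilon-1|=|p|^{p/(p-1)}$.
\end{itemize}

Since $F$ lifts the Frobenius of $\OO^\flat=W(\OO^\flat)/p$, Dwork's lemma shows that $(b,Fb,F^2b,\dots)$ is a sequence of ghost components for every $b\in W(\OO^\flat)$. Applying $\theta$, we get a ring homomorphism
\[
\Theta\colon W(\OO^\flat)\to W(\OO)
\]
such that $\Theta(b)$ has ghost components $\theta(F^ib)$. Put $\mu=[\epsilon]-1$ and $\xi=\sum_{i=0}^{p-1}[\epsilon^{1/p}]^i$, so that $\mu=\xi F^{-1}(\mu)$. Comparing ghost components gives
\begin{equation}\label{ETheta}
\Theta([x])=[x^\sharp],\qquad\Theta F=F\Theta,\qquad\Theta(\mu)=0,\qquad\Theta(\xi)=V(1).
\end{equation}
(In the last identity, both sides have ghost components $0,p,p,\dots$.) By the first identity, $\Theta$ is compatible with the reduction maps to $W_n(k)$.

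For a $p$-adically complete $\OO$-algebra $B$, consider the ideals
\[
I(B)=\bigcup_{\pi\in\mm}[\pi]W(B),\qquad I^\flat=\bigcup_{\pi\in\mm^\flat}[\pi]W(\OO^\flat).
\]
Clearly $\Theta(I^\flat)\subseteq I(\OO)$. Multiplication by $[\pi]$ multiplies the $i$th Witt component by $\pi^{p^i}$, and $|\pi|$ can be arbitrarily close to $1$. So $I(B)$ is stable under $V$ and contains every finitely supported vector with components in $\mm B$, and similarly for $I^\flat$. For $\pi\neq0$, the element $[\pi]$ is not a zero divisor in $W_n(\OO^\flat)=W(\OO^\flat)/p^n$. Hence
\begin{equation}\label{Esaturated}
I^\flat\cap p^nW(\OO^\flat)=p^nI^\flat.
\end{equation}

The components of $\mu$ lie in $\mm^\flat$. Let $\mu'$ be the vector obtained from $\mu$ by replacing all but the first $n$ components by zero. Then $\mu'\in I^\flat$ and $\mu'\equiv\mu\pmod{p^n}$. Put
\[
\nu=\Theta(\mu')\in I(\OO).
\]

\begin{lemma}\label{Lnu}
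We have $\nu\in p^nW(\OO)$ and $\nu-V\nu\in p^nI(\OO)$.
\end{lemma}

\begin{proof}
The first claim holds because $\Theta(\mu)=0$. The element $\mu'-\xi F^{-1}(\mu')$ lies in $I^\flat$ and is divisible by $p^n$, so it lies in $p^nI^\flat$ by \eqref{Esaturated}. By \eqref{ETheta} and the identity $V(1)y=V(Fy)$, its image under $\Theta$ is $\nu-V\nu$.
\end{proof}

Let $\AH(U)=\exp(\sum_{i\ge0}U^{p^i}/p^i)\in\ints_p[[U]]$ be the Artin--Hasse exponential. Recall that $y\mapsto\prod_i\AH(y_iU^{p^i})$ is a homomorphism $W(B)\to B[[U]]^\times$: in the universal case, its logarithm is linear in the ghost components of $y$. Setting $U=\pi$ shows that
\[
E\colon I(B)\to1+\mm B,\qquad E(y_0,y_1,\dots)=\prod_{i\ge0}\AH(y_i),
\]
is a well-defined homomorphism. It visibly satisfies $E\circ V=E$.

\begin{proposition}\label{Pkappa}
The map $y\mapsto E(\nu y)$ on $W(B)$ induces a homomorphism
\[
\kappa_B\colon W_n(B/\mm B)/(F-1)\longrightarrow B^\times/(B^\times)^{p^n},
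\]
which is functorial in $B$.
\end{proposition}

\begin{proof}
Let $\kappa(y)$ be the class of $E(\nu y)$. We have
\[
E(\nu\cdot Fy)=E(V(\nu\cdot Fy))=E(V(\nu)\cdot y),
\]
so $\kappa(Fy)=\kappa(y)$ by the second claim of Lemma~\ref{Lnu}. It follows that $\kappa(V^ny)=\kappa(F^nV^ny)=\kappa(p^ny)=1$. If $y\in I(B)$, then $\nu y\in p^nI(B)$ by the first claim, so again $\kappa(y)=1$. Finally, the kernel of $W(B)\to W_n(B/\mm B)$ is $I(B)+V^nW(B)$.
\end{proof}

Let $A=\OO\{X\}$ be the $p$-adic completion of $\OO[X]$, so that $A/\mm A=k[X]$. The vector $w$ of \eqref{Ew} gives a Kummer class $\kappa_A(w)$.

\begin{lemma}\label{Lorder}
No representative of $\kappa_A(w)$ is a $p$th power in $A$.
\end{lemma}

\begin{proof}
Choose $\lambda\in\OO$ with $\lambda^p=(\epsilon-1)^\sharp$, so that $|\lambda|^{p-1}=|p|$. The Teichm\"uller expansion of $\mu'$ shows that $\nu\in[\lambda^p]+pI(\OO)$. Let $\tilde w\in W(A)$ lift $w$. Up to $p$th powers, every representative then equals
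\[
E([\lambda^p]\tilde w)\in1+\lambda^p(\tilde w_0+\mm A).
\]
Suppose this is a $p$th power, and write it as $(1+\lambda b)^p$ with $b\in A[1/p]$. The expression $((1+\lambda b)^p-1)/\lambda^p$ is a monic polynomial in $b$ over $\OO$, and its value lies in $A$. So $b$ has Gauss norm at most $1$, that is, $b\in A$. Reducing modulo $\mm$ gives $\bar b^{\,p}+c\bar b=w_0$ in $k[X]$, for some $c\in k$. This is impossible, as $w_0$ has degree $u_1$, which is prime to $p$.
\end{proof}

Below, $\zeta$ runs over the $m$th roots of unity in $\mathbb F_p$, so that $[\zeta]\in\ints_p$. Given $a_j\in\ints/p^n$, choose integers $a_{j,\zeta}\equiv a_j[\zeta]/m\pmod{p^n}$. For $q\ge0$, we have in $\ints/p^n$
\begin{equation}\label{Eorthogonal}
\sum_\zeta a_{j,\zeta}[\zeta]^q=
\begin{cases}a_j&\text{if }q\equiv-1\pmod m,\\0&\text{otherwise.}\end{cases}
\end{equation}
We will also use repeatedly that, in a torsion-free $p$-adically complete ring, any element congruent to $1$ modulo $p^{n+2}$ is a $p^n$th power.

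\begin{corollary}[Reduction criterion]\label{Ctest}
Let $x_1,\dots,x_d\in\mm^\flat$ and $a_1,\dots,a_d\in\ints/p^n$. Suppose that for each $q\in J$ there is a lift $\eta_q\in W_n(\OO^\flat)$ of $c_q$ with $\sum_ja_j[x_j]^q=\mu\eta_q$. Put $\alpha_j=x_j^\sharp$. Then $\kappa_A(w)$ is represented by
\begin{equation}\label{Ef}
f=\prod_{j,\zeta}(1-[\zeta]\alpha_jX)^{-a_{j,\zeta}}.
\end{equation}
\end{corollary}

\begin{proof}
Lift $\eta_q$ to $W(\OO^\flat)$ for $q\in J$, and put $\eta_q=0$ and $c_q=0$ for the other $q\ge1$. By \eqref{Eorthogonal} and \eqref{Esaturated},
\[
\sum_{j,\zeta}a_{j,\zeta}[\zeta x_j]^q-\mu'\eta_q\in p^nI^\flat\qquad(q\ge1).
\]
For $p\nmid q$, apply $\Theta$, multiply by $q^{-1}[X]^q$, and apply $E$. We find that $\kappa_A(q^{-1}c_q[X]^q)$ is represented by
\[
f_q=\prod_{j,\zeta}\AH\bigl(([\zeta]\alpha_jX)^q\bigr)^{a_{j,\zeta}/q},
\]
where $q$th roots are taken in $1+\mm A$. Since $|\alpha_j|<1$, the $f_q$ tend to $1$ in $A$. The identity $\prod_{p\nmid q}\AH(U^q)^{1/q}=(1-U)^{-1}$, which is clear on taking logarithms, gives $\prod_{p\nmid q}f_q=f$. A long enough partial product represents $\kappa_A(w)$ and is congruent to $f$ modulo $p^{n+2}$.
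\end{proof}

\section{Lifting results}\label{Sresults}

We now construct the Kummer cover and show that it has good reduction.

\subsection{The Kummer cover}

\begin{proposition}\label{Pf}
There are a finite extension $K\subset C$ of $W(k)[1/p]$, with valuation ring $R$, and a function $f\in K(X)\cap R\{X\}^\times$ with the following properties.
\begin{enumerate}[\upshape(i)]
\item The function $f$ represents $\kappa_A(w)$.
\item For $1\le i\le n$, there are at most $u_i+1$ geometric points of $\proj^1_K$ at which the order of $f$ is not divisible by $p^i$.
\item For each $\zeta$, the function $f([\zeta]X)$ is a power of $f$ times a $p^n$th power in $K(X)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take the datum of Corollary~\ref{Cdeform}. Since $e-1$ is a nonzero element of $\varpi k[[\varpi]]$, the ring $k[[\varpi]]$ is finite over $k[[e-1]]$. As $C^\flat$ is algebraically closed, the continuous $k$-embedding $k[[e-1]]\to\OO^\flat$ with $e\mapsto\epsilon$ extends to a local homomorphism $k[[\varpi]]\to\OO^\flat$. We obtain a moment datum $(\epsilon,x,\eta)$ over $\OO^\flat$ that reduces to the initial datum. In particular, $x_j\in\mm^\flat$ and $\eta(T^q)$ lifts $c_q$.

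Proposition~\ref{Ppoints}, applied over $C^\flat$, gives $a_j\in p^{h_j}\ints/p^n\ints$ that satisfy the hypothesis of Corollary~\ref{Ctest}. So the function \eqref{Ef} satisfies (i). Changing the $\alpha_j$ modulo $p^{n+2}$ does not change the class of $f$. We may thus assume that they lie in a finite extension $K$, and that the $\alpha_j^m$ are nonzero and distinct. Property (iii) follows from the definition of the $a_{j,\zeta}$.

By \eqref{Eh}, we have $p^i\mid a_{j,\zeta}$ unless $q_j\le u_i$. If $m>1$, there are $(u_i+1)/m$ indices $j$ with $q_j\le u_i$, and each contributes at most $m$ points. The point $\infty$ does not contribute, by \eqref{Eorthogonal} with $q=0$. If $m=1$, there are $u_i$ such indices, and $\infty$ contributes at most one more point. This proves (ii).
\end{proof}

\subsection{Proof of Theorem~\ref{Tmain}}
Let $\bar B$ be the finite \'etale $k[X]$-algebra defined by $F(y)-y=w$, and let $Y\to\proj^1_k$ be the corresponding cover of smooth projective curves. It is totally ramified above $X=\infty$, where its completion is $k[[z]]/k[[t]]$. Since $X\mapsto\zeta X$ multiplies $w$ by $[\zeta]^{-1}$, the extension $k(Y)/k(X^m)$ is Galois, with group $G$. It suffices to lift $Y$ together with its $G$-action.

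Take $K$, $R$ and $f$ as in Proposition~\ref{Pf}. We may enlarge $K$ freely, and we assume that it contains the $p^n$th roots of unity. By Lemma~\ref{Lorder}, the field $L=K(X)(f^{1/p^n})$ has degree $p^n$ over $K(X)$. By (iii), it is Galois over $K(X^m)$. Let $\YY$ be the normalization of $\proj^1_R$ in $L$.

\smallskip
\emph{Step 1: the special fiber $\YY_k$ is integral, with normalization $Y$.}
Lift $\bar B$ to a finite \'etale $W(k)\{X\}$-algebra. Let $B_R$ and $B$ be its base changes to $R\{X\}$ and $A$. In $W_n(\bar B)$ we have $w=F(y)-y$, so $\kappa_B(w)=1$. By (i) and functoriality, $f$ is a $p^n$th power in $B$. The ring $B/p^{n+2}$ is the union of the rings $B_R/p^{n+2}$ as $R$ grows. So after enlarging $K$, the unit $f$ is a $p^n$th power in $B_R/p^{n+2}$, and hence $f=g^{p^n}$ for some $g\in B_R$.

The reduction of $B_R$ modulo a uniformizer of $R$ is the domain $\bar B$. Thus $B_R$ is a domain, and the Gauss valuation extends to $\Frac B_R$ with ramification index $1$ and residue field $k(Y)$. By Lemma~\ref{Lorder} and the normality of $R\{X\}$, the element $g$ has degree $p^n$ over $\Frac R\{X\}$, so it generates $\Frac B_R$. Therefore $L=K(X,g)$ is dense in $\Frac B_R$, and has the same residue field. Since $[k(Y):k(X)]=p^n$, the Gauss valuation has no other extension to $L$.

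Hence $\YY_k$ is irreducible and generically reduced, with function field $k(Y)$. It has no embedded points because $\YY$ is normal, so it is integral.

\smallskip
\emph{Step 2: $\YY$ is smooth over $R$.}
By Step 1 and flatness, the generic fiber $\YY_K$ is geometrically connected, and its genus is the arithmetic genus of $\YY_k$. Thus $\genus(\YY_K)\ge\genus(Y)$, with equality only if $\YY_k=Y$. Let $r_i$ be the number of points counted in (ii). The group $\ints/p^n$ has $p^i-p^{i-1}$ characters of order $p^i$. Each has a conductor of degree $r_i$ for the cover $\YY_K\to\proj^1_K$, and of degree $u_i+1$ for $Y\to\proj^1_k$. The Riemann--Hurwitz and conductor-discriminant formulas (\cite[VI]{Se}) give
\begin{align*}
2\genus(\YY_K)-2&=-2p^n+\sum_{i=1}^n(p^i-p^{i-1})\,r_i,\\
2\genus(Y)-2&=-2p^n+\sum_{i=1}^n(p^i-p^{i-1})(u_i+1).
\end{align*}
Since $r_i\le u_i+1$, the two genera are equal. So $\YY_k=Y$, and $\YY$ is smooth.

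\smallskip
\emph{Step 3: the group action.}
The group $\Gal(L/K(X^m))$ acts on $\YY$. At the Gauss valuation, $L/K(X^m)$ has residue extension $k(Y)/k(X^m)$, which is Galois of the same degree $mp^n$. Reduction therefore identifies $\Gal(L/K(X^m))$ with $G$. The completed local ring of $\YY$ at the point of $Y$ above $X=\infty$ has the form $R[[Z]]$, and its ring of $G$-invariants is $R[[S]]$ with $S=X^{-m}$. This is a lift of $k[[z]]/k[[s]]$. \qed

\begin{example}
Continuing Example~\ref{ExD9}, and replacing $f$ by $f^2$, we obtain the lift
\[
g^9=\frac{1+\alpha_1X}{1-\alpha_1X}\left(\frac{1+\alpha_2X}{1-\alpha_2X}\right)^3,
\]
where $\alpha_1$ and $\alpha_2$ are algebraic approximations of $(\epsilon-1)^\sharp$ and $((\epsilon^2-\epsilon)^{1/3})^\sharp$. A reflection acts by $(X,g)\mapsto(-X,1/g)$.
\end{example}

\subsection{\texorpdfstring{$D_{25}$ and $D_{27}$}{D25 and D27}}
Consider any local $D_{p^n}$-extension with $p$ odd, so that $m=2$. A reflection sends $X$ to $-X$ and inverts $\ints/p^n$. Equation \eqref{Egamma}, which was derived without any hypothesis on $u_1$, thus reads $-1=(-1)^{u_1}$. So $u_1$ is odd, and the extension lifts by Theorem~\ref{Tmain}. The groups $D_{25}$ and $D_{27}$ have local extensions only in characteristics $5$ and $3$ respectively, so the cases $(p,n)=(5,2)$ and $(3,3)$ give Theorem~\ref{Tdihedral}. \qed

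\end{document}
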